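\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[round]{natbib}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Fcal}{{\mathcal F}}
\newcommand{\Hcal}{{\mathcal H}}
\newcommand{\Ncal}{{\mathcal N}}
\newcommand{\Vcal}{{\mathcal V}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\fdot}{{\,\cdot\,}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
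\numberwithin{equation}{section}

\begin{document}

\title{Commutative models for Schatten norms along rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the irreducible families of linear combinations on which Schatten norms cannot be told apart from commutative $L_p$ norms. For every $0<p<\infty$ and every $S_p$-valued polynomial of one real variable, there is an $L_p$-valued polynomial, of at most the same degree, that has the same norm at every point. The case of degree one is the theorem of \cite{H:25} on planes in $S_p$. Conversely, an irreducible cone on which the Schatten $4$-norm is commutative lies over a rational normal curve. As an application, every two-weight $L_p$ inequality for the Hilbert transform holds for $S_p$-valued functions with the same constant. The proof multiplies eigenvalues by independent geometric Brownian motions, and rests on a maximum principle on a space of hyperbolic polynomials.
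\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the question of when a collection of Schatten norms can be reproduced by ordinary functions. Let $0<p<\infty$. We call a set $X\subseteq\R^{n+1}$ \emph{$p$-commutative} if for any operators $A_0,\ldots,A_n$ in the Schatten class $S_p$ there are real functions $f_0,\ldots,f_n$ in some $L_p$ space such that
\begin{equation}\label{eq:intro}
\|x_0A_0+\cdots+x_nA_n\|_{S_p}=\|x_0f_0+\cdots+x_nf_n\|_{L_p}\qquad\text{for all }x\in X.
\end{equation}
On such a set, every inequality between the $L_p$ norms of these linear combinations is also an operator inequality, with no loss in the constants.

For a long time such inequalities were transferred one at a time. \cite{M:67} treated Clarkson's inequalities. Hanner's inequality was proved by \cite{TJ:74} for even $p$, and by \cite{BCL:94} for $p\ge4$ and $1\le p\le4/3$. \cite{H:25} then showed that every real two-dimensional subspace of $S_p$ is isometric to a subspace of $L_p$. In other words, $\R^2$ is $p$-commutative. This settled Hanner's inequality in the remaining range, and his construction also recovers the Bessis--Moussa--Villani (BMV) conjecture, first proved by \cite{S:13}. He showed as well that the embedding theorem fails in dimension three.

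These two results decide the matter for linear spaces. They leave open which other sets are $p$-commutative, and in particular whether there are curved examples involving more than two operators. We answer this question for all irreducible cones, a class that contains the cone over any connected real analytic manifold. Such a cone is $p$-commutative for every $p$ if and only if it lies over a \emph{rational normal curve} (Theorem~\ref{T:char}). The positive half says that for every $n$ and all $A_0,\ldots,A_n\in S_p$ there are $f_0,\ldots,f_n\in L_p$ with
\begin{equation}\label{eq:intro2}
\|A_0+sA_1+\cdots+s^nA_n\|_{S_p}=\|f_0+sf_1+\cdots+s^nf_n\|_{L_p}\qquad\text{for all }s\in\R.
\end{equation}
For $n=1$ this is Hein\"avaara's theorem. For $n\ge2$ it is new to our knowledge, and the span of the $A_i$ need not embed into $L_p$.

Many natural configurations lie on rational normal curves. One consequence of \eqref{eq:intro2} is that any finite family of operators subject to two real linear relations has the same norms as a family of functions subject to the same relations. Another comes from writing \eqref{eq:intro2} in a Lagrange basis, which produces the Cauchy kernel $1/(s-t)$. We find that for $1\le p<\infty$ and arbitrary weights $\sigma,\omega$ on the line, the Hilbert transform has the same norm from $L_p(\sigma;S_p)$ to $L_p(\omega;S_p)$ as it has on scalar functions (Theorem~\ref{T:hilbert}, where this norm is defined). Boundedness in the unweighted case with $1<p<\infty$ is classical; see e.g.\ \cite{BGM:86}. For general weights and $p\ne1,2$ we know of no earlier bound with any constant. Such an extension is not automatic, since there are bounded operators on $L_p$ that are unbounded on $L_p(S_p)$; see \citet[Chapter~8]{P:98}.

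Hein\"avaara's proof is based on an explicit measure in the plane. Our argument uses no such formula. The trace of a Hermitian matrix polynomial of degree $n$ is a scalar polynomial of degree at most $n$. If the eigenvalues $\lambda_i$ are multiplied by independent lognormal factors $\xi_i$ of large variance, then one term dominates the trace, so that $\E|\sum_i\lambda_i\xi_i|^p$ is asymptotically proportional to $\sum_i|\lambda_i|^p$. The difficulty is to do this at all points of the curve at once, while keeping the characteristic polynomial real-rooted and its coefficients of the right degrees. We show that this is possible to second order, which yields an optimality condition and then a maximum principle.

Maximum principles are obtained from second order optimality conditions in this way by \citet[Sections~3 and~5]{CLS:19}, for diffusions on probability measures. Diffusions of characteristic polynomials are studied by \cite{BZ:14}. Our deformation argument is a real version of the classical smoothness of Severi varieties; see \citet[Section~4.7]{Se:06}. Rational curves enter through the fact that a positive semidefinite matrix polynomial in one variable is a sum of squares. The resulting classification resembles that of \cite{BSV:16} for sums of squares on real varieties, although here only curves survive.

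Two limits of the classification should be stated. Its negative half is proved with $p=4$, and we do not describe the $p$-commutative cones for other individual exponents. We also do not classify reducible sets, such as finite configurations.

Notation is fixed in the next subsection. Section~\ref{sec:hyp} introduces the hyperbolic polynomials we work with, and Section~\ref{sec:opt} proves the optimality conditions. The main results are in Section~\ref{sec:models}, and their applications in Section~\ref{sec:appl}. The appendices contain the negative half of the classification.

\subsection{Notation and basic definitions}

We fix $n\ge1$ and, unless stated otherwise, $0<p<\infty$.

\begin{itemize}
\item $S_p$ is the space of compact operators $B$ on complex $\ell_2$ with $\|B\|_p^p=\tr|B|^p<\infty$. Matrices are regarded as elements of $S_p$. For a tuple $A=(A_0,\ldots,A_n)$ of operators or numbers and $x\in\R^{n+1}$, we write $\langle A,x\rangle=\sum_ix_iA_i$. The standard basis of $\R^{n+1}$ is $e_0,\ldots,e_n$, and $\Sph^n$ is the unit sphere.

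\item $\Fcal_k$ is the space of real homogeneous polynomials of degree $k$ in $u=(u_1,u_2)$, together with zero.

\item A \emph{cone} is a set invariant under multiplication by all real numbers. It is \emph{irreducible} if, whenever a product of two real polynomials vanishes on it, so does one of the factors. Examples are the cone over a connected real analytic manifold, and the real cone over an irreducible projective variety whose real points are Zariski dense.

\item A \emph{rational normal cone} in $\R^{n+1}$ is a set of the form
\[
C=\{\tau\gamma(u)\colon\tau\in\R,\ u\in\R^2\},
\]
where $\gamma=(\gamma_0,\ldots,\gamma_n)$ is a basis of $\Fcal_n$. It is a real algebraic set. Indeed, for the monomial basis it is cut out by the equations $x_ix_{j+1}=x_{i+1}x_j$.
\end{itemize}

A \emph{commutative model} of $A\in S_p^{n+1}$ on a set $X\subseteq\R^{n+1}$ is a finite Borel measure $\mu$ on $\Sph^n$ such that
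\[
\|\langle A,x\rangle\|_p^p=\int|\langle a,x\rangle|^p\,\mu(da),\qquad x\in X.
\]
Such a measure exists if and only if \eqref{eq:intro} can be satisfied. In one direction take $f_i(a)=a_i$. In the other, weight the underlying measure by $|f|^p$ and push it forward under $f/|f|$. For every basis $x^0,\ldots,x^n$ of $\R^{n+1}$, compactness of the sphere gives a constant $\kappa$ such that
\begin{equation}\label{eq:mass}
\mu(\Sph^n)\le\kappa\sum_{i=0}^n\int|\langle a,x^i\rangle|^p\,\mu(da)
\end{equation}
for all $\mu$. This bound will let us take weak limits of models.

\begin{example}\label{E:lagrange}
Let $\ell_0,\ldots,\ell_n\in\Fcal_1$ be pairwise linearly independent, and set $\gamma_i=\prod_{k\ne i}\ell_k$. At a nontrivial zero of $\ell_i$, the vector $\gamma$ is a nonzero multiple of $e_i$. Hence $\gamma$ is a basis of $\Fcal_n$. The corresponding rational normal cone contains $e_0,\ldots,e_n$, and it contains
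\[
\big(1/\ell_0(u),\ldots,1/\ell_n(u)\big)
\]
whenever no $\ell_i(u)$ is zero.
\end{example}

\section{Hyperbolic polynomials over binary forms}\label{sec:hyp}

We replace matrix polynomials by their characteristic polynomials. This section collects what we need about the latter.

\subsection{Roots and factors}

For $N\ge1$, let $\Vcal_N$ be the finite-dimensional space of polynomials
\[
Q(u,z)=\sum_{k=1}^Nq_k(u)z^{N-k},\qquad q_k\in\Fcal_{kn}.
\]

\begin{definition}
A polynomial $P\in z^N+\Vcal_N$ is called \emph{hyperbolic} if $P(u,\fdot)$ has only real roots for every $u\in\R^2$. The set of these polynomials is denoted by $\Hcal_N$. We call $P\in\Hcal_N$ \emph{regular} if its roots are simple and nonzero for at least one $u$.
\end{definition}

We write $\lambda^P(u)\in\R^N$ for the vector of roots, in any order. Note that $\lambda^P(\tau u)=\tau^n\lambda^P(u)$ up to the order. If $A_0,\ldots,A_n$ are Hermitian $N\times N$ matrices and $\gamma$ is a basis of $\Fcal_n$, then
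\begin{equation}\label{eq:charpoly}
P(u,z)=\det\big(z-\langle A,\gamma(u)\rangle\big)
\end{equation}
lies in $\Hcal_N$.

\begin{lemma}\label{L:basic}
\begin{enumerate}
\item\label{b1} $\Hcal_N$ is closed. If $f\in C(\R^N)$ is symmetric and $u\in\R^2$, then $P\mapsto f(\lambda^P(u))$ is continuous on $\Hcal_N$.
\item\label{b2} For $P\in\Hcal_N$, the function $u\mapsto\sum_i\lambda_i^P(u)$ belongs to $\Fcal_n$.
\item\label{b3} If $J\subset\R^2$ contains $Nn+1$ pairwise linearly independent vectors, then the set $\{P\in\Hcal_N\colon|\lambda^P(u)|\le c\text{ for all }u\in J\}$ is compact for every $c<\infty$.
\item\label{b4} Every $P\in\Hcal_N$ is a product of hyperbolic polynomials, each of which is regular or equal to $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{b1} follows from the continuity of the roots of a monic polynomial. The function in \ref{b2} is minus the coefficient of $z^{N-1}$. In \ref{b3}, each coefficient of $P$ is bounded on $J$, and a binary form of degree at most $Nn$ is determined by its values on $J$.

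\ref{b4}: Give $u_1,u_2$ weight one and $z$ weight $n$. Then $P$ is weighted homogeneous, and so are its irreducible factors in $\R[u_1,u_2,z]$. They can be taken monic in $z$ because $P$ is, so they are hyperbolic. By Gauss's lemma each is irreducible over $\R(u_1,u_2)$, and therefore has a nonzero discriminant with respect to $z$. Unless the factor equals $z$, its constant term in $z$ is nonzero as well.
\end{proof}

We also use the following theorem of \cite{R:37}; see \citet[Theorem~5.1]{AKLM:98}. Suppose a monic polynomial in $z$ has coefficients that are real analytic in $s$ near $s_0\in\R$, and has only real roots for all real $s$ near $s_0$. Then its roots can be labeled so as to be real analytic near $s_0$.

\subsection{The covariance polynomial}

Given $P\in\Hcal_N$, a point $u$, and a labeling $\lambda_1,\ldots,\lambda_N$ of the roots at $u$, set
\[
P_i(z)=\prod_{k\ne i}(z-\lambda_k),\qquad P_{ij}(z)=\prod_{k\ne i,j}(z-\lambda_k).
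\]
If the roots are simple, then $P_1,\ldots,P_N$ form a basis of the polynomials of degree less than $N$. The \emph{covariance polynomial} of $P$ is
\[
\Gamma_P(u;z,w)=\sum_{i=1}^N\lambda_i^2P_i(z)P_i(w).
\]
It is the covariation rate of $P(u,z)$ and $P(u,w)$ when the roots move as independent geometric Brownian motions. The next lemma provides a square root of $\Gamma_P$ that is polynomial in $u$ with the correct degrees.

\begin{lemma}\label{L:sos}
For every $P\in\Hcal_N$ there are $Q_1,\ldots,Q_R\in\Vcal_N$ such that
\begin{equation}\label{eq:sos}
\Gamma_P(u;z,w)=\sum_{r=1}^RQ_r(u,z)Q_r(u,w).
\end{equation}
If the roots at $u$ are simple and we write $Q_r(u,\fdot)=-\sum_i\eta_{ri}P_i$, then
\begin{equation}\label{eq:eta}
\sum_{r=1}^R\eta_{ri}\eta_{rj}=\lambda_i^2\delta_{ij},\qquad 1\le i,j\le N.
\end{equation}
\end{lemma}

\begin{proof}
Let $B_{kl}(u)$ be the coefficient of $z^{N-k}w^{N-l}$ in $\Gamma_P$. It is a symmetric homogeneous polynomial of degree $k+l$ in the roots. Expressing it through the coefficients of $P$ shows that $B_{kl}\in\Fcal_{(k+l)n}$. Since the roots are real, the matrix $B(u)$ is positive semidefinite for every $u\in\R^2$.

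A real symmetric matrix polynomial in one variable that is positive semidefinite on $\R$ is of the form $MM^\top$, for a real and possibly rectangular matrix polynomial $M$; see \cite{D:76} or \citet[Section~7]{CLR:80}. Apply this to $B(s,1)$. The identity $B_{kk}(s,1)=\sum_rM_{kr}(s)^2$ forces $\deg M_{kr}\le kn$. Thus
\[
Q_r(u,z)=\sum_{k=1}^Nu_2^{kn}M_{kr}(u_1/u_2)\,z^{N-k}
\]
lies in $\Vcal_N$, and \eqref{eq:sos} holds. Finally, \eqref{eq:eta} follows by comparing the coefficients of $P_i(z)P_j(w)$ in \eqref{eq:sos}.
\end{proof}

\begin{example}
Let $n=1$ and $P=z^2-|u|^2$, whose roots are $\pm|u|$. Then $\Gamma_P=2|u|^2(zw+|u|^2)$. One can take $Q_1=\sqrt2\,u_1z$, $Q_2=\sqrt2\,u_2z$, and $Q_3=\sqrt2\,|u|^2$.
\end{example}

\section{Optimality conditions}\label{sec:opt}

If $P$ has simple roots at every $u\ne0$, then $P+\e Q_r$ is hyperbolic for small $\e$. At a multiple root this can fail, and the straight lines must be replaced by curves. Theorem~\ref{T:var} shows that the curves can be chosen with accelerations that cancel. Corollary~\ref{C:opt} is the resulting second order condition. Dots denote derivatives with respect to $\e$ at $\e=0$.

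\begin{theorem}\label{T:var}
Let $P\in\Hcal_N$. There are finitely many curves $\e\mapsto P^r_\e\in\Hcal_N$, defined for small $|\e|$ and with $P_0^r=P$, that have the following property. For every $u\in\R^2$, the roots of $P_\e^r(u,\fdot)$ can be arranged in vectors $\lambda^r(\e)\in\R^N$ that are smooth near $\e=0$, start from a common vector $\lambda$, and satisfy
\begin{equation}\label{eq:var}
\sum_r\dot\lambda_i^r\dot\lambda_j^r=\lambda_i^2\delta_{ij}
\qquad\text{and}\qquad
\sum_r\ddot\lambda_i^r=0,\qquad 1\le i,j\le N.
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: Reduction to regular polynomials.} Factor $P$ as in Lemma~\ref{L:basic}\ref{b4}, listing repeated factors separately. Suppose the theorem holds for the regular factors. Vary one of them at a time, keep the others fixed, and collect all the resulting curves. Each curve moves only the roots of its own factor, and a factor $z$ has the root $0$. Hence \eqref{eq:var} holds for $P$.

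We may therefore assume that $P$ is regular. After a linear change of coordinates in $\R^2$, its roots at $u=(1,0)$ are simple and nonzero. We abbreviate $u=(s,1)$ by $s$. Let $Z$ be the finite set of real $s$ at which $P$ has a multiple root.

Take $Q_1,\ldots,Q_R$ from Lemma~\ref{L:sos}. By \eqref{eq:eta}, their values at $(1,0)$ span a space of dimension $N$. We number them so that the values of $Q_1,\ldots,Q_N$ are linearly independent. Let $G(s)$ be the $N\times N$ matrix whose $(k,r)$ entry is the coefficient of $z^{N-k}$ in $Q_r(s,z)$. Its determinant is the dehomogenization of a form that does not vanish at $(1,0)$. Thus
\begin{equation}\label{eq:G}
\det G\not\equiv0\qquad\text{and}\qquad\deg G_{kr}\le kn.
\end{equation}

\emph{Step 2: The roots near $Z$.} By Rellich's theorem, near each point of $Z$ the roots can be labeled as holomorphic functions $\lambda_1(s),\ldots,\lambda_N(s)$ that are real for real $s$. The coefficients
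\[
\eta_{ri}(s)=-\frac{Q_r(s,\lambda_i(s))}{\prod_{k\ne i}(\lambda_i(s)-\lambda_k(s))}
\]
from Lemma~\ref{L:sos} are then meromorphic. By \eqref{eq:eta} they satisfy $|\eta_{ri}|\le|\lambda_i|$ at real $s\notin Z$, so they have no poles in $Z$.

Let $U\subset\C$ be a union of disjoint closed discs centered at the points of $Z$. We take them so small that all $\lambda_i$ and $\eta_{ri}$ are holomorphic near $U$, and neither $\det G$ nor the discriminant of $P$ vanishes on $U\setminus Z$. By analytic continuation, both \eqref{eq:eta} and the identity $Q_r=-\sum_i\eta_{ri}P_i$ hold on all of $U$.

Let $\Acal$ be the real Banach algebra of continuous functions on $U$ that are holomorphic in the interior and real on $U\cap\R$. Let $\Acal[z]_{<N}$ be the space of polynomials in $z$ of degree less than $N$ with coefficients in $\Acal$. If $Z$ is empty, both spaces are zero. Define
\[
F\colon(z^N+\Vcal_N)\times\Acal^N\to\Acal[z]_{<N},\qquad
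F(\tilde P,\tilde\lambda)=\tilde P|_U-\prod_{i=1}^N(z-\tilde\lambda_i).
\]
This map is smooth and vanishes at $(P,\lambda)$.

If $F(\tilde P,\tilde\lambda)=0$ and $\tilde P$ is close enough to $P$, then $\tilde P\in\Hcal_N$. Indeed, over $U\cap\R$ its roots are the real numbers $\tilde\lambda_i(s)$. The complement of the interior of $U$ in the real projective line is compact, and the roots of $P$ are real and simple there. This persists under small real perturbations.

\emph{Step 3: $F$ is a submersion at $(P,\lambda)$.} Its derivative there is
\[
\Lambda(Q,\eta)=Q|_U+\sum_{i=1}^N\eta_iP_i,\qquad Q\in\Vcal_N,\ \eta\in\Acal^N.
\]
To see that $\Lambda$ is onto, let $f\in\Acal[z]_{<N}$, and identify polynomials in $z$ with their coefficient vectors. The vector $G^{-1}f$ is continuous on $U\setminus Z$ and meromorphic in the interior of $U$, with poles only in $Z$. Let $\rho$ be the sum of its principal parts. Then $\rho$ is a real rational vector function that vanishes at infinity, and $h=G^{-1}f-\rho$ lies in $\Acal^N$.

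The rational vector $G\rho$ can have poles only in $Z$, but it equals $f-Gh$ on $U$. It is therefore a polynomial. By \eqref{eq:G} its $k$-th entry has degree less than $kn$, so it defines an element $Q\in\Vcal_N$. Consequently
\[
f=Q|_U+\sum_{r=1}^Nh_rQ_r=Q|_U-\sum_{i=1}^N\Big(\sum_{r=1}^Nh_r\eta_{ri}\Big)P_i
\]
lies in the range of $\Lambda$.

If $\Lambda(Q,\eta)=0$, then $Q$ determines $\eta$ on $U\setminus Z$, and hence on $U$. So $\ker\Lambda$ is finite-dimensional, and in particular complemented. The implicit function theorem now gives a smooth map $\chi$ from a neighborhood of $0$ in $\ker\Lambda$ into $F^{-1}(0)$, such that $\chi(0)=(P,\lambda)$ and the derivative of $\chi$ at $0$ is the inclusion.

\emph{Step 4: The curves.} For $1\le r\le R$, the vector $v_r=(Q_r,(\eta_{ri})_i)$ lies in $\ker\Lambda$. Put $\chi_r(\e)=\chi(\e v_r)$. Differentiating $F(\chi_r(\e))=0$ twice gives
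\[
\Lambda\ddot\chi_r=\sum_{i\ne j}\eta_{ri}\eta_{rj}P_{ij}.
\]
By \eqref{eq:eta} the right-hand sides sum to zero. Thus $v=\sum_{r=1}^R\ddot\chi_r$ belongs to $\ker\Lambda$, and we can add the curve $\chi_0(\e)=\chi(-\e^2v/2)$. Then
\begin{equation}\label{eq:acc}
\dot\chi_0=0,\qquad\dot\chi_r=v_r\quad(1\le r\le R),\qquad\sum_{r=0}^R\ddot\chi_r=0.
\end{equation}
Let $P_\e^r$ be the first component of $\chi_r(\e)$ for $0\le r\le R$. It is hyperbolic for small $|\e|$ by Step~2.

\emph{Step 5: Verification of \eqref{eq:var}.} The case $u=0$ is trivial, and by homogeneity we may rescale any other $u$. If $u=(s,1)$ with $s\in Z$, let $\lambda^r(\e)$ be the second component of $\chi_r(\e)$ evaluated at $s$. Then \eqref{eq:var} follows from \eqref{eq:acc} and \eqref{eq:eta}.

In all remaining cases the roots of $P(u,\fdot)$ are simple, so they continue to smooth functions of $\e$. Differentiating $P_\e^r(u,z)=\prod_i(z-\lambda_i^r(\e))$ yields
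\[
\dot P^r=-\sum_i\dot\lambda_i^rP_i,\qquad
\ddot P^r=-\sum_i\ddot\lambda_i^rP_i+\sum_{i\ne j}\dot\lambda_i^r\dot\lambda_j^rP_{ij}.
\]
The first identity and Lemma~\ref{L:sos} give the first half of \eqref{eq:var}. Summing the second over $r$ and using \eqref{eq:acc} then leaves $\sum_i(\sum_r\ddot\lambda_i^r)P_i=0$, which is the second half.
\end{proof}

Let $L$ denote the generator of $N$ independent driftless geometric Brownian motions,
\[
Lg(\lambda)=\frac12\sum_{i=1}^N\lambda_i^2\,\partial_i^2g(\lambda).
\]

\begin{corollary}\label{C:opt}
Let $J\subset\R^2$ be finite, and let $g_u\in C^2(\R^N)$ be symmetric for each $u\in J$. If $P_*$ minimizes $P\mapsto\sum_{u\in J}g_u(\lambda^P(u))$ over $\Hcal_N$, then
\[
\sum_{u\in J}Lg_u\big(\lambda^{P_*}(u)\big)\ge0.
\]
\end{corollary}

\begin{proof}
The objective has a nonnegative second derivative along each curve of Theorem~\ref{T:var}. By the chain rule and \eqref{eq:var}, the sum of these second derivatives is twice the displayed expression.
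\end{proof}

\section{Existence of commutative models}\label{sec:models}

Let $W_1,\ldots,W_N$ be independent standard Brownian motions, and set $\xi_i(t)=e^{W_i(t)-t/2}$. For a continuous function $f$ on $\R^N$ of polynomial growth, define
\[
T_tf(\lambda)=\E\big[f(\lambda_1\xi_1(t),\ldots,\lambda_N\xi_N(t))\big].
\]

\subsection{Maximum principle and moment asymptotics}

Corollary~\ref{C:opt} implies that $T_t$ preserves linear inequalities between the roots at different points.

\begin{theorem}\label{T:max}
Let $J\subset\R^2$ be finite, and for each $u\in J$ let $f_u\in C(\R^N)$ be symmetric and of polynomial growth. If
\[
\sum_{u\in J}f_u\big(\lambda^P(u)\big)\ge0\qquad\text{for all }P\in\Hcal_N,
\]
then the same is true with $T_tf_u$ in place of $f_u$, for every $t\ge0$.
\end{theorem}

\begin{proof}
By adding points with $f_u=0$, we may assume that $J$ is as in Lemma~\ref{L:basic}\ref{b3}. Choose an even integer $m\ge2$ such that $f_u(\lambda)=o(|\lambda|^m)$ at infinity for all $u\in J$. Set
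\[
v(\lambda)=1+\sum_i\lambda_i^m,\qquad V(P)=\sum_{u\in J}v(\lambda^P(u)),\qquad K=\frac{m(m-1)}2.
\]
Then $Lv\le Kv$ and $T_tv\le e^{Kt}v$, and $V$ has compact sublevel sets in $\Hcal_N$.

Fix $\delta>0$. Since $f_u/v$ vanishes at infinity, there are symmetric $g_u\in C_c^\infty(\R^N)$ with $|f_u-g_u|\le\delta v$. The functions $(t,\lambda)\mapsto T_tg_u(\lambda)$ are bounded and of class $C^{1,2}$, and they satisfy $\partial_tT_tg_u=LT_tg_u$. Define
\[
h_u(t,\lambda)=T_tg_u(\lambda)+2\delta e^{(K+1)t}v(\lambda),\qquad
\Psi(t,P)=\sum_{u\in J}h_u\big(t,\lambda^P(u)\big).
\]
Then $\partial_th_u>Lh_u$, the function $\Psi$ is continuous, and $\Psi(0,\fdot)\ge\delta V>0$.

Suppose $\Psi$ is not everywhere positive. The set $\{\Psi\le0\}$ is compact over bounded time intervals, so it contains a point $(t_*,P_*)$ with $t_*>0$ minimal. Then $\Psi(t_*,P_*)=0$, the polynomial $P_*$ minimizes $\Psi(t_*,\fdot)$, and $\partial_t\Psi(t_*,P_*)\le0$. On the other hand, Corollary~\ref{C:opt} gives
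\[
\partial_t\Psi(t_*,P_*)>\sum_{u\in J}Lh_u\big(t_*,\lambda^{P_*}(u)\big)\ge0.
\]
This contradiction shows that $\Psi>0$. Hence
\[
\sum_{u\in J}T_tf_u\big(\lambda^P(u)\big)\ge-3\delta e^{(K+1)t}V(P),
\]
and it remains to let $\delta\to0$.
\end{proof}

We call $\phi\colon\R\to\R$ \emph{$p$-homogeneous} if $\phi(y)=\alpha y_+^p+\beta y_-^p$ for some $\alpha,\beta\in\R$, where $y_\pm=\max(\pm y,0)$. For such functions, $T_t$ turns a function of the trace into a trace as $t\to\infty$.

\begin{lemma}\label{L:jump}
If $\phi$ is $p$-homogeneous and $\lambda\in\R^N$, then
\[
\lim_{t\to\infty}\frac{\E\big[\phi\big(\sum_j\lambda_j\xi_j(t)\big)\big]}{\E[\xi_1(t)^p]}=\sum_{i=1}^N\phi(\lambda_i).
\]
\end{lemma}

\begin{proof}
Let $t>0$, and let $\E_i$ denote expectation under the probability measure with density $\xi_i(t)^p/\E[\xi_i(t)^p]$. Splitting according to the largest factor, we write the quotient as
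\[
\sum_{i=1}^N\E_i\Big[\phi\Big(\sum_j\lambda_j\frac{\xi_j(t)}{\xi_i(t)}\Big);\ \xi_i(t)=\max_j\xi_j(t)\Big].
\]
The integrands are bounded uniformly in $t$. For $j\ne i$, the logarithm of $\xi_j(t)/\xi_i(t)$ is Gaussian under $\E_i$, with mean $-pt$ and variance $2t$. These ratios therefore tend to zero in probability, and the $i$-th term converges to $\phi(\lambda_i)$.
\end{proof}

\subsection{Existence and characterization}

We come to the first main result. For Hermitian matrices it reproduces the positive and negative parts separately.

\begin{theorem}\label{T:main}
Let $C\subseteq\R^{n+1}$ be a rational normal cone, let $A=(A_0,\ldots,A_n)$ be a tuple of Hermitian $N\times N$ matrices, and let $0<p<\infty$. There is a finite Borel measure $\mu$ on $\Sph^n$ such that
\begin{equation}\label{eq:main}
\tr\phi(\langle A,x\rangle)=\int\phi(\langle a,x\rangle)\,\mu(da)
\end{equation}
for every $x\in C$ and every $p$-homogeneous function $\phi$.
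\end{theorem}

\begin{proof}
Let $\gamma$ be a basis of $\Fcal_n$ that defines $C$. Since $\phi(\tau\fdot)$ is again $p$-homogeneous for $\tau\in\R$, it suffices to treat $x=\gamma(u)$. Fix a set $J_0\subset\R^2$ of $n+1$ pairwise linearly independent vectors. Then $\gamma(J_0)$ is a basis of $\R^{n+1}$.

Let $J\supseteq J_0$ be finite. The vectors
\[
\big(\langle a,\gamma(u)\rangle_+^p,\ \langle a,\gamma(u)\rangle_-^p\big)_{u\in J},\qquad a\in\Sph^n,
\]
form a compact subset of the nonnegative orthant that does not contain the origin. The convex cone they generate is therefore closed. We claim that it contains
\[
\big(\tr\langle A,\gamma(u)\rangle_+^p,\ \tr\langle A,\gamma(u)\rangle_-^p\big)_{u\in J}.
\]
If not, the separation theorem gives $p$-homogeneous functions $\phi_u$ such that
\begin{equation}\label{eq:sep}
\sum_{u\in J}\phi_u(b(u))\ge0\quad\text{for all }b\in\Fcal_n,
\qquad
\sum_{u\in J}\tr\phi_u\big(\langle A,\gamma(u)\rangle\big)<0.
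\end{equation}
Put $f_u(\lambda)=\phi_u(\lambda_1+\cdots+\lambda_N)$. By Lemma~\ref{L:basic}\ref{b2} and the first inequality in \eqref{eq:sep}, these functions satisfy the hypothesis of Theorem~\ref{T:max}. Apply its conclusion to the polynomial \eqref{eq:charpoly}, divide by $\E[\xi_1(t)^p]$, and let $t\to\infty$. Lemma~\ref{L:jump} yields
\[
0\le\sum_{u\in J}\sum_{i=1}^N\phi_u\big(\lambda_i^P(u)\big)=\sum_{u\in J}\tr\phi_u\big(\langle A,\gamma(u)\rangle\big).
\]
This contradicts \eqref{eq:sep} and proves the claim.

Hence the set of measures that satisfy \eqref{eq:main} for all $x\in\gamma(J)$ and all $\phi$ is nonempty. It is weakly compact by \eqref{eq:mass}, and it decreases as $J$ grows. Any measure in the intersection of these sets over all finite $J\supseteq J_0$ has the required property.
\end{proof}

\begin{corollary}\label{C:main}
Every rational normal cone is $p$-commutative for every $0<p<\infty$. In particular, \eqref{eq:intro2} holds.
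\end{corollary}

\begin{proof}
The real-linear map
\[
B\mapsto2^{-1/p}\begin{pmatrix}0&B\\B^*&0\end{pmatrix}
\]
preserves $\|\fdot\|_p$ and has Hermitian values. So Theorem~\ref{T:main}, with $\phi=|\fdot|^p$, provides a commutative model for every tuple of square matrices. For $A\in S_p^{n+1}$, let $\Pi_k$ be the projection onto the first $k$ coordinates of $\ell_2$, and let $\mu_k$ be a model of $(\Pi_kA_i\Pi_k)_i$. We have $\|\Pi_kB\Pi_k\|_p\to\|B\|_p$ for every $B\in S_p$. By \eqref{eq:mass} the sequence $(\mu_k)$ has a weak limit point, and this is a model of $A$.
\end{proof}

The second main result states that there are no other irreducible examples. The assumption that $X$ spans the ambient space is harmless, since one can always pass to the span.

\begin{theorem}\label{T:char}
Let $X$ be an irreducible cone that spans $\R^{n+1}$. The following are equivalent:
\begin{enumerate}
\item\label{c1} $X$ is $p$-commutative for every $0<p<\infty$.
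\item\label{c2} For $p=4$, every tuple of real symmetric $2\times2$ matrices has a commutative model on $X$.
\item\label{c3} $X$ is contained in a rational normal cone.
\end{enumerate}
\end{theorem}

Corollary~\ref{C:main} shows that \ref{c3} implies \ref{c1}, which trivially implies \ref{c2}. The remaining implication is proved in Appendix~\ref{app:char}. In particular, conics and twisted cubics have the property. Irreducible plane cubics with infinitely many real points do not, even when they are rational, and neither does any piece of an analytic surface in projective space.

\section{Examples and applications}\label{sec:appl}

\subsection{Pencils}

For $n=1$ the rational normal cone is all of $\R^2$, and we obtain different proofs of two known results. Corollary~\ref{C:main} becomes the embedding theorem of \cite{H:25}.

Next, let $A_0,A_1$ be positive semidefinite and let $p$ be a positive integer. Taking $\phi(y)=y_-^p$ and $x=e_0,e_1$ in \eqref{eq:main} shows that $\mu$ is carried by $\{a_0\ge0,\ a_1\ge0\}$. Therefore
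\[
\tr(A_0+sA_1)^p=\int(a_0+sa_1)^p\,\mu(da)
\]
has nonnegative coefficients in $s$. This is the theorem of \cite{S:13}, in the form shown by \cite{LS:04} to be equivalent to the BMV conjecture.

\subsection{Operators with two linear relations}

\begin{corollary}\label{C:two}
Every set of at most $n+3$ vectors that spans $\R^{n+1}$ is $p$-commutative for every $0<p<\infty$.
\end{corollary}

\begin{proof}
After a linear change of coordinates, the set is contained in $\{e_0,\ldots,e_n,v,w\}$ for some $v,w$. Suppose first that all $v_i$ and $w_i$ are nonzero and the ratios $v_i/w_i$ are distinct. Example~\ref{E:lagrange} with $\ell_i(u)=u_1/v_i+u_2/w_i$ gives a rational normal cone that contains the set, so Corollary~\ref{C:main} applies.

In general, fix $A\in S_p^{n+1}$ and approximate $(v,w)$ by pairs of this kind. The corresponding models have bounded mass, by \eqref{eq:mass} applied to $e_0,\ldots,e_n$. Any weak limit point is a model of $A$ on the original set.
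\end{proof}

Equivalently, suppose $B_1,\ldots,B_m\in S_p$ satisfy $\sum_j\alpha_jB_j=\sum_j\beta_jB_j=0$ with $\alpha,\beta\in\R^m$. Then there are real functions $f_1,\ldots,f_m\in L_p$ with $\|f_j\|_p=\|B_j\|_p$ that satisfy the same two relations. To see this, apply the corollary to the images of the standard basis vectors in $\R^m/\mathrm{span}\{\alpha,\beta\}$. The case where this quotient has dimension at most one is trivial.

\subsection{Polynomials on the circle}

The next result transfers sampling and concentration inequalities, such as those of Marcinkiewicz--Zygmund and Remez type, together with their best constants. It includes the range $p\le1$.

\begin{corollary}\label{C:circle}
Let $0<p<\infty$, and let $\sigma,\omega$ be finite Borel measures on the unit circle. Suppose that $\int|g|^p\,d\omega\le\int|g|^p\,d\sigma$ for every complex polynomial $g$ of degree at most $n$. Then
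\[
\int\|F\|_p^p\,d\omega\le\int\|F\|_p^p\,d\sigma
\]
for every polynomial $F(\zeta)=\sum_{k=0}^nF_k\zeta^k$ with coefficients in $S_p$.
\end{corollary}

\begin{proof}
Consider the binary form $B(u)=\sum_kF_k(u_1+iu_2)^k(u_1-iu_2)^{n-k}$. At the point $u=(\cos\frac\theta2,\sin\frac\theta2)$ it equals $e^{-in\theta/2}F(e^{i\theta})$. In the same way, every $b\in\Fcal_n$ corresponds to a complex polynomial $g_b$ of degree at most $n$. Corollary~\ref{C:main}, applied to the coefficients of $B$, thus gives a finite measure $\mu$ on $\Fcal_n$ such that
\[
\|F(\zeta)\|_p^p=\int|g_b(\zeta)|^p\,\mu(db),\qquad|\zeta|=1.
\]
Now integrate the scalar inequality with respect to $\mu$.
\end{proof}

\subsection{The two-weight Hilbert transform}

Let $1\le p<\infty$, let $\sigma,\omega$ be locally finite Borel measures on $\R$, and let $E$ be a Banach space. Following \cite{LT:13}, we test the Hilbert transform on separated supports, which avoids choosing a regularization of the kernel. Let $\Ncal_p(\sigma,\omega;E)\in[0,\infty]$ be the least constant $\Ncal$ such that
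\[
\int_K\Big\|\int_{K'}\frac{F(t)}{s-t}\,\sigma(dt)\Big\|_E^p\,\omega(ds)\le\Ncal^p\int_{K'}\|F(t)\|_E^p\,\sigma(dt)
\]
for all disjoint compact sets $K,K'\subset\R$ and all simple functions $F\colon K'\to E$.

\begin{theorem}\label{T:hilbert}
For all such $p$, $\sigma$ and $\omega$, one has $\Ncal_p(\sigma,\omega;S_p)=\Ncal_p(\sigma,\omega;\R)$.
\end{theorem}

\begin{proof}
Only the inequality $\le$ needs proof, so assume $\Ncal=\Ncal_p(\sigma,\omega;\R)$ is finite. Fix $K$, $K'$ and a simple function $F\colon K'\to S_p$. Partition $K'$ into nonempty Borel sets $I_0,\ldots,I_n$ of diameter at most $\delta$, such that $F$ takes a constant value $B_i$ on each $I_i$. Choose $t_i\in I_i$.

Let $H$ and $H_\delta$ be the operators from $L_p(K',\sigma;E)$ to $L_p(K,\omega;E)$ whose kernels on $K\times I_i$ are $1/(s-t)$ and $1/(s-t_i)$, respectively. These kernels differ by at most $\delta/\dist(K,K')^2$. Hence $\|H-H_\delta\|\le c\delta$, where $c$ depends on neither $\delta$ nor $E$.

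Apply Corollary~\ref{C:main} to the operators $A_i=\sigma(I_i)B_i$ and the cone of Example~\ref{E:lagrange} with $\ell_i(u)=u_1-t_iu_2$. We obtain real functions $g_i\in L_p(\mu)$ such that
\[
\|g_i\|_p=\|A_i\|_p\qquad\text{and}\qquad
\Big\|\sum_i\frac{g_i}{s-t_i}\Big\|_p=\Big\|\sum_i\frac{A_i}{s-t_i}\Big\|_p,\quad s\in K.
\]
(If the partition has only one set, this is trivial.) Define $f\colon K'\to L_p(\mu)$ by $f=g_i/\sigma(I_i)$ on $I_i$, with $f=0$ there if $\sigma(I_i)=0$. Then $\|f\|=\|F\|$ and $\|H_\delta f\|=\|H_\delta F\|$. By Fubini's theorem, the scalar inequality gives $\|Hf\|\le\Ncal\|f\|$. Therefore
\[
\|HF\|\le\|H_\delta f\|+c\delta\|F\|\le(\Ncal+2c\delta)\|F\|,
\]
and we let $\delta\to0$.
\end{proof}

\begin{example}
Take $\sigma$ and $\omega$ with disjoint finite supports. The theorem then says that every real weighted Cauchy matrix $\big(\alpha_j\beta_i/(s_j-t_i)\big)_{j,i}$ has the same norm on $\ell_p(S_p)$ as on $\ell_p$.
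\end{example}

\appendix

\section{Proof of Theorem~\ref{T:char}}\label{app:char}

It remains to deduce \ref{c3} from \ref{c2}. There is nothing to prove for $n=1$, so let $n\ge2$. We choose coordinates in which $e_0,\ldots,e_n\in X$. For a quadratic form $q$ in the dual variables $a$, we write $q(\partial)$ for the corresponding differential operator. Then
\begin{equation}\label{eq:apolar}
q(\partial)^2\langle a,\fdot\rangle^4=24\,q(a)^2.
\end{equation}

Fix three distinct indices $i,j,k$, and let $Y\subseteq\R^3$ be the image of $X$ under $x\mapsto(x_i,x_j,x_k)$. This is an irreducible cone that contains the three coordinate vectors. It inherits property~\ref{c2}. Indeed, extend a triple of matrices by $A_l=0$ for $l\ne i,j,k$, and take a model $\mu$ on $X$. Since $e_l\in X$, we get $\int a_l^4\,\mu(da)=0$ for these $l$. So $\mu$ is a model of the triple on $Y$.

We claim that some nonzero quadratic form vanishes on $Y$. Otherwise, Lemma~\ref{L:apolar} below gives a nondegenerate indefinite form $q$ such that $q(\partial)^2$ annihilates every quartic form vanishing on $Y$. In suitable linear coordinates $y_0,y_1,y_2$ on $\R^3$ we have $q(\partial)=\pm(\partial_0\partial_1-\partial_2^2)$. Consider
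\[
B(y)=\begin{pmatrix}y_0&y_2/2\\y_2/2&y_1\end{pmatrix},\qquad
\tr B(y)^4=y_0^4+y_1^4+y_2^2(y_0^2+y_0y_1+y_1^2)+\frac18y_2^4.
\]
A direct computation gives $q(\partial)^2\tr B(y)^4=-4+3=-1$. Let $\mu$ be a model of this pencil on $Y$. The quartic form $\tr B(y)^4-\int\langle a,y\rangle^4\mu(da)$ vanishes on $Y$, so \eqref{eq:apolar} yields
\[
-1-24\int q(a)^2\,\mu(da)=0.
\]
This is impossible, and the claim follows.

A quadratic form that vanishes at the coordinate vectors has no square terms. Thus, for any distinct $i,j,k$, there is a nontrivial relation
\begin{equation}\label{eq:conic}
\alpha\,x_jx_k+\beta\,x_ix_k+\beta'x_ix_j=0\qquad\text{on }X.
\end{equation}
Let $X^\circ$ be the set of points of $X$ with no zero coordinate. If a polynomial $g$ vanishes on $X^\circ$, then $x_0\cdots x_ng$ vanishes on $X$, and so does $g$ by irreducibility.

Consider the functions $1/x_0,\ldots,1/x_n$ on $X^\circ$. Any two of them are linearly independent, since $X$ spans $\R^{n+1}$. Any three are linearly dependent by \eqref{eq:conic}. Hence there are pairwise linearly independent $\ell_0,\ldots,\ell_n\in\Fcal_1$ such that
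\[
1/x_i=\ell_i(1/x_0,1/x_1),\qquad x\in X^\circ,\quad 0\le i\le n.
\]
This places $X^\circ$ in the rational normal cone of Example~\ref{E:lagrange}. The polynomials that define this cone vanish on $X^\circ$, and therefore on $X$.\qed

\section{An auxiliary lemma}

\begin{lemma}\label{L:apolar}
Let $Y$ be an irreducible cone that spans $\R^3$, and suppose that no nonzero quadratic form vanishes on $Y$. Then there is a nondegenerate indefinite real quadratic form $q$ such that $q(\partial)^2$ annihilates every quartic form that vanishes on $Y$.
\end{lemma}

\begin{proof}
If no nonzero quartic form vanishes on $Y$, any such $q$ will do. Otherwise, let $F$ be a nonzero form of least degree that vanishes on $Y$. Its degree is $3$ or $4$, and it is irreducible because $Y$ is. The cone $Y$ contains infinitely many lines, for otherwise a product of nonzero linear forms would vanish on it, and hence so would one of the factors. By B\'ezout's theorem, every form that vanishes on $Y$ is thus a multiple of $F$.

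\emph{Case 1: $\deg F=4$.} We need $q(\partial)^2F=0$. By minimality of the degree, the gradient of $F$ does not vanish identically on $Y$, so $F$ takes both signs. For $q=\langle\fdot,y\rangle^2$ we have $q(\partial)^2F=24F(y)$. The forms of signature $(2,1)$ make up a connected set, being an orbit of the matrices with positive determinant, and its closure contains all these squares. Hence $q\mapsto q(\partial)^2F$ takes both signs on this set, and vanishes somewhere on it.

\emph{Case 2: $\deg F=3$.} Let $W$ be the space of quadratic forms $q$ with $q(\partial)F=0$. These are three linear conditions, so $\dim W\ge3$. If $q\in W$ and $\ell$ is linear, then $q(\partial)(\ell F)$ is a directional derivative of $F$, and so $q(\partial)^2(\ell F)=0$. It therefore suffices to find a nondegenerate indefinite element of $W$. If $W$ contains a definite form $q_0$, take $q_1\in W$ not proportional to it. Simultaneous diagonalization shows that $q_1-\tau q_0$ is nondegenerate and indefinite for some $\tau$. So we only need to rule out that every element of $W$ is degenerate.

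Suppose this is the case. The sum of two linearly independent forms of rank one has rank two, so $W$ contains a form $q_0$ of rank two. In suitable coordinates, write $q_0$ and a general $q\in W$ as
\[
q_0=\begin{pmatrix}M_0&0\\0&0\end{pmatrix},\qquad
q=\begin{pmatrix}M&b\\b^\top&c\end{pmatrix},
\]
where $M_0$ is an invertible $2\times2$ matrix. For all $\e$ we have
\[
0=\det(q_0+\e q)=\e c\det(M_0+\e M)-\e^2b^\top\adj(M_0+\e M)b.
\]
This gives $c=0$, $b^\top\adj(M_0)b=0$, and $b^\top\adj(M)b=0$. The vectors $b$ that occur form a linear space, which by the second identity has dimension at most one.

If this space is zero, then $W$ consists of forms in $a_0,a_1$, and by dimension it contains all of them. The second derivatives of $F$ in $y_0,y_1$ then vanish, so $y_2^2$ divides $F$.

If it is a line, we may assume it is spanned by $(1,0)^\top$. The third identity shows that the lower right entry of $M$ vanishes whenever $b\ne0$, and hence on all of $W$. Every $q\in W$ is then divisible by $a_0$, and by dimension $W$ contains all such forms. Thus $\partial_0F=0$, so $F$ is a binary cubic and has a real linear factor.

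Both conclusions contradict the irreducibility of $F$.
\end{proof}

\end{document}
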